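\documentclass[a4paper,10pt,twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\title[Representations of dimension one]{A Colmez-type equivalence for mod $p$ representations of the $p$-adic quaternion group}
\author{Claude}
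\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $p$ be odd and let $D$ be the quaternion division algebra over $\Qp$, so that $\cO_D^\times$ is the automorphism group of a formal group $H$ of height two. The representations of $D^\times$ occurring in the mod $p$ Jacquet--Langlands correspondence are known in many cases to have Gelfand--Kirillov dimension one. We classify all admissible mod $p$ representations of this dimension with a central character, up to finite dimensional ones. The dual of each is the space of sections of an equivariant vector bundle on four copies of $H/\pm1$, and every intertwining map is a differential operator. This gives an equivalence with a category of semilinear representations over Laurent series fields, an analogue of Colmez's functor for a group without unipotent elements. We deduce that the multiplicity of such a representation is divisible by four, and that its number of infinite dimensional constituents stays bounded on restriction to arbitrarily small open subgroups.
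\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The mod $p$ and $p$-adic representation theory of $GL_2(\Qp)$ rests on Colmez's functor, which turns a representation into a module over a Laurent series field with a semilinear group action (cf.\ \cite{Col}). The variable of this field comes from a unipotent subgroup. The other inner form of $GL_2(\Qp)$, the unit group of the quaternion division algebra $D$, has no unipotent elements, and no comparable description of its representations has been available. Its irreducible mod $p$ representations are finite dimensional, whereas the representations of arithmetic interest have infinite length.

The main source of such representations is the Lubin--Tate space. Kohlhaase studied its coordinate ring as an Iwasawa module \cite{Koh}, Sheth showed that sections of equivariant line bundles on its coverings are dual to locally analytic representations \cite{She}, and Scholze used the cohomology of the tower to define a Jacquet--Langlands functor \cite{Sch}. Under genericity hypotheses, the resulting representations $\mathrm{JL}(\bar\rho)$ have Gelfand--Kirillov dimension one (cf.\ \cite{Pas}, \cite{HW1}). The reduction of any admissible Banach representation with an infinitesimal character has dimension at most one (cf.\ \cite{DPS}, Theorem 6.1). Finite length and irreducibility theorems have been obtained by studying associated graded modules (cf.\ \cite{HW2}, \cite{LW}, \cite{Din}, \cite{Xia}). The aim of this article is to describe the representations themselves. We prove a converse to the geometric constructions: \emph{every} mod $p$ representation of dimension one, whatever its origin, comes from an equivariant vector bundle.

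To state the result, let $p$ be odd, let $k\supseteq\mathbb F_{p^2}$ be a field with $q$ elements, and let $H=\operatorname{Spf}k[[x]]$ be the formal group of height two with $[p](x)=x^{p^2}$ and $[-1](x)=-x$. The norm one group $D^1$ acts on $H$ and preserves the Weil pairings $e_{q^n}$. Consider finite dimensional continuous semilinear representations $V$ of $D^1$ over one of the fields $k((x^{2q^m}))$, $m\ge0$, with the following property. For some $\kappa>0$, all large $n$ and all $Y$ in a lattice of $\operatorname{Lie}D^1$,
\[
\exp(q^nY)\ \text{ acts on $V$ as }\ e_{q^n}(Yx,x)+O(x^{\kappa q^{2n}}).
\]
We call them \emph{Weil modules}. A morphism is an equivariant map which is linear over $k((x^{2q^m}))$ for some $m$, that is, an equivariant differential operator. Our main result (cf.\ Theorem \ref{main}) is an exact anti-equivalence of categories
\[
\frac{\left\{\begin{array}{c}\text{admissible smooth $k$-representations of $D^\times$ with}\\ \text{central character $\chi$ and dimension at most one}\end{array}\right\}}{\{\text{finite dimensional representations}\}}
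\ \simeq\
\left\{\begin{array}{c}\text{Weil modules on which}\\ \text{$-1$ acts by $\chi(-1)$}\end{array}\right\}.
\]
If $\pi$ corresponds to $V$, then $\pi^\vee$ agrees, up to finite kernel and cokernel, with a lattice in $\operatorname{Ind}_{\Qp^\times D^1}^{D^\times}V$. There is a similar equivalence for every open subgroup of $D^1$. No infinitesimal character, Casimir relation or genericity condition is assumed.

The difficulty is to produce the operator of multiplication by a power of $x$ from the group action alone. The subgroup $\exp(q^n\fl)$, for a Lie lattice $\fl$, acts commutatively up to an error of order $q^{2n}$. So a module has an approximate support in the character variety of $\fl$. The proof consists of three steps.
\begin{enumerate}[leftmargin=*]
\item[1.] The Weil pairing defines a moment map from the universal cover of $H$ to this character variety. By interpolation along orbits of a torus, we approximate a fixed power of $x$ by quotients of linear combinations of the functions $e_{q^n}(Yx,x)$, with denominators of small valuation (Theorem \ref{image}).
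\item[2.] We show that every module of dimension one is supported on the image of the moment map, up to an error of order $q^{2n}$ (Theorem \ref{support}). This uses the Fargues--Fontaine curve and a capacity argument.
\item[3.] We replace $e_{q^n}(Yx,x)$ by $\exp(q^nY)$ in the approximations of step 1. By step 2, the resulting operators converge.
\end{enumerate}
The comparison of commutators with Frobenius powers has precedents in \cite{Cha} and \cite{AWZ}. The shape of the answer is suggested by the lattice model of the classical Weil representation.

We give two applications. First, the number of infinite dimensional constituents of a representation of dimension one is bounded independently of the open subgroup to which it is restricted (Corollary \ref{uniform}). Second, for $p\geq5$ its multiplicity is divisible by four (Corollary \ref{four}). Ruling out multiplicity two is a key step in \cite{HW2} and \cite{Xia}; here the number four appears as $[\Qp^\times:\Qp^{\times2}]$.

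Our results concern height two, the base field $\Qp$ and coefficients of characteristic $p$. We do not determine the least $m$ that can be used for a given representation.

\subsection*{Notation and conventions}
We take for $H$ the formal group of a supersingular elliptic curve over $\mathbb F_{p^2}$ whose Frobenius is $p$, base changed to $k$. Thus $\operatorname{End}H=\cO_D$, and $D^1$ acts on $k[[x]]$ by $(\gamma f)(x)=f(\gamma^{-1}x)$. Let $\mathfrak g\subset D$ be the trace zero subspace, with its anisotropic trace form. Fix a unit $\mathbf i\in\mathfrak g$ and a uniformizer $\Pi\in\mathfrak g$ which anticommute.

The letter $G$ denotes either an open subgroup of $D^1$ or the group $D^\times$. In the second case all representations have a fixed central character. Put $\fl=p^a\cO_D\cap\mathfrak g$, where $a\geq1$ is such that $\exp\fl\subseteq G$. Fix a basis $X_1=p^a\mathbf i,X_2,X_3$ of $\fl$.

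The letter $C$ denotes a complete algebraically closed field containing $k$, with a valuation $v$ of value group $\mathbb R$. In any ring with a valuation, $f\equiv_Pg$ means that $f-g$ has valuation at least $P$. For an operator $\phi$ on a valued space we use the valuation $w(\phi)=\inf_{u\ne0}(v(\phi u)-v(u))$.

\section{The formal group of height two and its moment map}
This section is commutative in nature. We introduce the moment map and prove the approximation theorem of step 1.

\subsection{Iwasawa algebras of deep congruence subgroups}
The groups $G_n=\exp(q^n\fl)$ are uniform and normal in $D^\times$. Let $\Lambda=k[[G_0]]$, with maximal ideal $\fm$, and put $b_j=\exp(X_j)-1$. Let $R=k[[\fl]]$ be the completed group ring of the additive group $\fl$, with group elements written $[Y]$. Then $R=k[[z_1,z_2,z_3]]$, where $z_j=[X_j]-1$. The ring $\gr\Lambda$ is the polynomial ring on the symbols of the $b_j$ (cf.\ \cite{DDMS}, Theorem 7.24), and we identify it with $k[z_1,z_2,z_3]$. Define continuous linear maps
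\[
\sigma_n:R\longrightarrow\Lambda,\qquad [Y]\longmapsto\exp(q^nY).
\]

\begin{lemma}\label{sigma}
The map $\sigma_n$ commutes with conjugation by $D^\times$ and is a ring homomorphism modulo $\fm^{q^{2n}}$. Moreover, $\sigma_{n+1}(f)=\sigma_n(f^q)$ and $\sigma_n(z_j^i)=b_j^{iq^n}$.
\end{lemma}
\begin{proof}
We have $\exp(q^nY)\exp(q^nY')\in\exp(q^n(Y+Y'))G_{2n}$ and $G_{2n}\subseteq1+\fm^{q^{2n}}$. The remaining assertions follow from the definition, since $f\mapsto f^q$ is $k$-linear.
\end{proof}

A \emph{point} is a continuous $k$-algebra homomorphism $\theta:R\to\cO_C$ which does not kill the maximal ideal. Equivalently, it is a nontrivial continuous character $\fl\to1+\fm_C$, and we write $\theta(Y)$ for $\theta([Y])$. The group $D^\times$ acts on points. Elements of $\cO_C\otimes_kR$ are viewed as functions on the set of points.

\subsection{The Weil pairing and nilpotent points}
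Lift each Weil pairing $e_{p^n}$ on $H[p^n]$ to a power series in two variables. For $\xi,\xi'\in H(\cO_C)=\fm_C$, the relations $e_{p^{n+1}}(\alpha,\beta)^p=e_{p^n}(p\alpha,p\beta)$ show that there is a unique element $\langle\xi,\xi'\rangle\in1+\fm_C$ with
\begin{equation}\label{pairing}
\langle\xi,\xi'\rangle\equiv e_{p^n}(p^{-n}\xi,p^{-n}\xi')^{p^n}\pmod{\xi^{p^n},\xi'^{p^n}}\qquad(n\ge1).
\end{equation}
This pairing is given by a power series over $k$ with exponents in $\mathbb Z[1/p]$. It is nonzero, alternating and $\Qp$-bilinear, and $\langle\gamma\xi,\gamma\xi'\rangle=\langle\xi,\xi'\rangle^{\Nrd\gamma}$ for $\gamma\in D^\times$.

Let $\Qp^\times$ act trivially on $k[[x^2]]$, and put
\[
A=\operatorname{Ind}_{\Qp^\times D^1}^{D^\times}k[[x^2]]=\prod_{\tau\in\Delta}k[[x^2]].
\]
Here $\Delta=\{1,\zeta,\Pi,\zeta\Pi\}$, where $\zeta\in\Zp[\mathbf i]$ is a unit whose norm is not a square. Let $\widetilde A$ be the completed perfection of $A$, and let $v$ be the minimum of the four $x$-adic orders. Put $A_m=A^{q^m}$ for $m\in\mathbb Z$. The \emph{moment map} is the $D^\times$-equivariant continuous homomorphism
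\[
\vartheta:R\longrightarrow\widetilde A,\qquad [Y]\longmapsto\big(\langle\tau Y\tau^{-1}x,x\rangle\big)_{\tau\in\Delta}.
\]
Write $\vartheta_n(f)=\vartheta(f)^{q^n}$. By (\ref{pairing}), the first component of $\vartheta_n([Y])$ is $e_{q^n}(Yx,x)$ modulo $x^{q^{2n}}$, and similarly for the others. Taking Frobenius powers, we obtain
\begin{equation}\label{level}
\vartheta_n(R)\subseteq A_m+\{v\geq q^{2n-m}\}\qquad(n\geq0,\ m\leq n).
\end{equation}
Evaluating the $\tau$-component of $\vartheta$ at $\xi\in\fm_C\setminus\{0\}$ gives a character $\theta_{\tau,\xi}$ of $\fl$. We call these characters \emph{nilpotent points}.

We use the following facts about the Fargues--Fontaine curve of $C$ (cf.\ \cite{FF}, Chapters 4, 6 and 8). The bundle $\cE=\cO(1/2)$ is stable of rank two and degree one, with $H^0(\cE)=H(\cO_C)$ and $\mathcal{E}nd(\cE)=D\otimes_{\Qp}\cO$. Line bundles are classified by their degree, $H^0(\cO)=\Qp$, and there is an isomorphism $\ell:1+\fm_C\to H^0(\cO(1))$. A nonzero section of $\cO(2)$ is a product $\ell(u)\ell(u')$, and the unordered pair of lines $u^{\Qp},u'^{\Qp}$ is unique. These identifications are compatible with isometric $k$-embeddings of $C$.

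For a suitable isomorphism $\wedge^2\cE\cong\cO(1)$, we have $\ell\langle\xi,\xi'\rangle=\xi\wedge\xi'$. Indeed, for $\xi\neq0$ the morphism $\langle\xi,-\rangle$ of Banach--Colmez spaces comes from a map $\cE\to\cO(1)$, by the equivalence of \cite{LB}. This map kills the subbundle $\cO\xi$, so it is a scalar multiple of $\xi\wedge-$. By antisymmetry, the scalar does not depend on $\xi$.

\begin{lemma}\label{curve}
\begin{enumerate}[leftmargin=*]
\item[1.] Each point $\theta$ has an invariant $\det\theta\in H^0(\cO(2))$, which is unchanged by $D^\times$ and compatible with isometric $k$-embeddings.
\item[2.] The map $(\tau,\xi)\mapsto\theta_{\tau,\xi}$ is a bijection from $\Delta\times(\fm_C\setminus\{0\})/\pm1$ onto the set of points with $\det\theta=0$. These points are injective on $\fl$.
\item[3.] For $0\ne X\in\mathfrak g$ and $u\neq1$, the solutions of $\langle X\xi,\xi\rangle=u$ form at most two orbits under the norm one group of $\Qp(X)$.
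\end{enumerate}
\end{lemma}
\begin{proof}
A point corresponds to the nonzero traceless map $\hat\theta:\cE\to\cE(1)$ with $\ell(\theta(Y))=\operatorname{tr}(Y\hat\theta)$. Define $\det\theta=\det\hat\theta$. This gives 1.

If the determinant vanishes, the kernel $\mathcal K$ of $\hat\theta$ is a line subbundle, and $\hat\theta$ induces a nonzero map $\cE/\mathcal K\to\mathcal K(1)$. Hence $\deg\mathcal K\geq0$, and $\mathcal K=\cO\xi$ by stability. It follows that $\theta(Y)=\langle Y\xi,\xi\rangle^c$ with $c\in\Qp^\times$. Conversely, every such character has determinant zero and determines $(c,\xi)$ up to $(\lambda^{-2}c,\lambda\xi)$. Since $\Nrd\Delta$ represents $\Qp^\times/\Qp^{\times2}$, we get the bijection in 2. Further, $Y\xi\wedge\xi=0$ forces $Y\xi\in\Qp\xi$, and then $Y=0$ because $D$ is a division algebra.

In 3, put $E=\Qp(X)$. The cokernel of $E\xi\otimes_{\Qp}\cO\to\cE$ has length one and is supported at the zero of $\ell(u)$. The fibre of $\cE$ there has only two $E$-stable quotient lines, so there are at most two possibilities for $E\xi$. Finally, replacing $\xi$ by $\lambda\xi$, with $\lambda\in E^\times$, raises $\langle X\xi,\xi\rangle$ to the power $\Nrd\lambda$.
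\end{proof}

\subsection{Interpolation along orbits of a torus}
Fix $0\neq X\in\fl$, and put $T_j=\exp(p^j\Zp X)$ and $T=T_0$. Let $\theta$ be a point which is injective on the rank two lattice $[X,\fl]$. Then $T$ acts freely on the orbit of $\theta$. Put $U=\theta([X,\fl])$ and $U_\rho=\{u\in U:u\equiv_\rho1\}$. As $v(u-1)$ is bounded on $U\setminus U^p$, there are $\alpha,\beta>0$ with
\[
\theta(Y)\equiv_\alpha1\quad(Y\in\fl),\qquad [U:U_\rho]\geq\beta\rho^2\quad(\rho>0).
\]
We say that $\theta$ has \emph{type} $(\alpha,\beta)$.

\begin{lemma}\label{linear}
There is $c=c(\alpha,\beta)$ such that, for every $N\geq1$, there are finitely many $u_i\in U$ and $a_i\in\cO_C$, and an element $a\in\cO_C$ with $v(a)\leq c\sqrt N$, satisfying
\[
\sum_ia_iu_i^s\equiv_Na\cdot1_{p\Zp}(s)\qquad(s\in\Zp).
\]
\end{lemma}
\begin{proof}
Define $\rho$ by $\alpha(\beta\rho^2-1)=N$. Let $u_0=1,u_1,\dots$ represent $U/U_\rho$, and put $\Sigma=\sum_{i\neq0}v(u_i-1)\geq N$. Let $\Omega(S)=\prod_i(S-u_i)$ and $\Omega_i=\Omega/(S-u_i)$. Since $U$ is a group, $v(\Omega'(u_i))=\Sigma$ for every $i$.

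For $g=\sum g_j(S-1)^j$, put $\lambda(g)=\sum_{j<p}(-1)^jg_j$. Lucas' congruence gives $\lambda(S^s)=1_{p\Zp}(s)$ for integers $s\geq0$. On the disc $v(S-1)\geq\rho$, the polynomials $\Omega$ and $\Omega_i$ have valuation at least $\Sigma$. So their first $p$ coefficients in $S-1$ have valuation at least $\Sigma-p\rho$. Now apply $\lambda$ to
\[
S^s=\sum_iu_i^s\,\Omega_i/\Omega'(u_i)+\Omega g,\qquad g\in\cO_C[S],
\]
and multiply by an element $a$ of valuation $p\rho$. This proves the congruence for integers $s\ge0$, and hence on $\Zp$.
\end{proof}

\begin{proposition}\label{interp}
Given $\alpha,\beta,\varepsilon>0$, there is $\delta>0$ with the following property. Let $Z$ be a finite union of $T$-orbits of points of type $(\alpha,\beta)$. Let $P$ be large enough, depending on $Z$, and let $J$ be maximal with $p^J\leq\delta P$. Then for every $\theta\in Z$ there are $h\in\cO_C\otimes_kR$ and $a\in\cO_C$ such that
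\[
v(a)\leq\varepsilon P,\qquad h\equiv_Pa\cdot1_{T_J\theta}\ \text{ on }Z.
\]
\end{proposition}
\begin{proof}
In a congruence of this form, call $P$ the precision and $v(a)$ the cost. Taking $p$-th powers multiplies both by $p$. By translation, it suffices to treat one point $\theta$ in each orbit.

Write $\theta_s(Y)=\theta(e^{s\operatorname{ad}X}Y)$. For $s\in p^j\Zp$ we have
\[
\theta_s(Y)\equiv_{\alpha p^{2j}}\theta(Y)\,\theta([X,Y])^s.
\]
Write $u_i=\theta([X,Y_i])$ in Lemma \ref{linear}. On $T_j\theta$, the function $\sum_ia_i^{p^j}\theta(Y_i)^{-1}[Y_i]$ then approximates $1_{T_{j+1}\theta}$ with precision $\min(p^jN,\alpha p^{2j})$ and cost at most $cp^j\sqrt N$. Assume that $1/\alpha\leq p^j\leq P$. If $P\leq\alpha p^{2j}$, take $N=P/p^j$. Otherwise take $N=\alpha p^j$ and pass to a suitable Frobenius power. In both cases we obtain precision $P$ at a cost of at most
\[
c\sqrt{p^jP}+pcP/\sqrt{\alpha p^j}.
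\]
Multiply these functions for $j_0\leq j<J$. If $j_0$ is large and $\delta$ is small in terms of $\alpha,\beta,\varepsilon$, the product approximates $1_{T_J\theta}$ on $T_{j_0}\theta$ with precision $P$ and cost at most $\varepsilon P/2$.

It remains to separate $Z_1=T_{j_0}\theta$ from $Z_2=Z\setminus Z_1$. Let $I_{\theta'}\subset\cO_C\otimes R$ be the ideal of a point $\theta'$. By compactness, some nonzero $\varpi\in\fm_C$ lies in $I_{\theta'}+I_{\theta''}$ for all $\theta'\in Z_1$ and $\theta''\in Z_2$. Let $r$ be the number of $T_{j_0}$-orbits in $Z$. Choose one point in each of the $rp^l$ orbits of $T_{j_0+l}$, and let $\mathfrak I_i$ be the product of the ideals of the chosen points in $Z_i$. Induction on the number of factors gives $\varpi^{rp^l}=h_1+h_2$ with $h_i\in\mathfrak I_i$.

The values of a function at $\theta'$ and $\theta'_s$ agree to valuation $\alpha p^{v_p(s)}$. Hence $v(h_i)\geq\alpha lp^l/2$ on $Z_i$. Thus $h_2$ approximates $1_{Z_1}$ on $Z$, with a ratio of cost to precision which tends to zero as $l\to\infty$. Fix $l$ so that this ratio is below $\varepsilon/2p$. For large $P$, a Frobenius power of $h_2$ has precision $P$ and cost at most $\varepsilon P/2$. Its product with the preceding function is the required $h$.
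\end{proof}

\subsection{The image of the moment map}
Since $\tau X_1\tau^{-1}=\pm X_1$, the element $\vartheta(z_1)$ has the same finite order on all four factors. We denote this order by $\kappa_0$.

\begin{theorem}\label{image}
For every $\varepsilon>0$ there is $m\geq0$ such that, for all large $n$,
\[
\{f\in A_m:v(f)\geq\varepsilon q^{2n}\}\subseteq\vartheta_n(R)+\{v\geq q^{2n}\}.
\]
\end{theorem}
\begin{proof}
Take $q^n$-th roots and put $P=q^n$. We have to find $\delta'>0$ such that, for large $P$ and $q^i\leq\delta'P$, each $f\in A_{-i}$ with $v(f)\geq\varepsilon P$ lies in $\vartheta(R)+\{v\geq P\}$. It is enough to prove this conclusion for $f^{q^l}$, with $l$ independent of $\varepsilon$, because we may then apply it to $f^{1/q^l}$ and $\varepsilon/q^l$.

Choose $t\in C$ of valuation $\kappa_0$. Let $Z$ be the set of nilpotent points with $\theta(z_1)=t$. They all have $v(\xi)=1$. By Lemma \ref{curve}, $Z$ consists of boundedly many orbits of $T=\exp(\Zp X_1)$. After enlarging $C$, we may therefore assume that $Z$ does not grow under further extension. We regard elements of $\widetilde A$ as functions on $Z$.

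\emph{Approximate solutions.} We claim that there is $c_1>0$ such that, if $\theta_{\tau,\xi'}(z_1)\equiv_{P'}t$ with $P'$ large, then $\xi'\equiv_{c_1P'^2}\xi$ for some $\theta_{\tau,\xi}\in Z$. Note that $v(\xi')=1$. Choose $Y\in\fl$ with $[X_1,Y]\ne0$. Applying $\exp(p^jY)$ changes $\xi'$ by an element of valuation at least $p^{2j}$. It changes $\theta_{\tau,\xi'}(z_1)$ by an element of valuation at most $c_2p^j$, since the order of $\langle Y'x,x\rangle-1$ is bounded for $Y'\in\fl\setminus p\fl$. Take $j$ maximal with $c_2p^j<P'$. Then $\vartheta(z_1)-t$ has nonconstant valuation on the closed perfectoid disc $v(x-\xi')\geq p^{2j}$. So it is not a unit there, and it vanishes at a point over some extension of $C$. This point belongs to $Z$, which proves the claim.

\emph{Interpolation.} Take $\delta$ and $J$ from Proposition \ref{interp}. On each $T_J$-orbit in $Z$, the function $f$ is constant to valuation $p^{2J}/q^i$. This is at least $P$ if $\delta'=\min(1,\delta^2/p^2)$. As $v(f)\geq\varepsilon P$, an $\cO_C$-linear combination $h\in\cO_C\otimes R$ of the functions in that proposition satisfies $h\equiv_Pf$ on $Z$.

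\emph{Descent.} Put $L=\max(1,q/c_1)$, choose $r$ with $LP\leq q^r<qLP$, and let $B=A_{-r}$. By (\ref{level}), there is a continuous homomorphism $\vartheta':R\to B$ with $\vartheta'\equiv_{LP}\vartheta$. Let $s=x^{2/q^r}$. Adding to $\vartheta'(z_1)$ a monomial in $s$ of exponent prime to $p$ if necessary, we can also arrange that $v(d\vartheta'(z_1)/ds)\leq LP+1$ on each factor.

Via $\vartheta'$, the ring $B$ is finite free over $k[[z_1]]$. Form $B_C=\cO_C\otimes_{k[[z_1]]}B$, with $z_1\mapsto t$. Each factor of $B_C$ has the form $\cO_C[s]/(W)$, where $W$ is a Weierstrass polynomial with $v(W')\leq LP+1$ at every root. By Lagrange interpolation, an element of $B_C$ whose values at all roots have valuation at least $P'$ is divisible by a scalar of valuation $P'-LP-1$.

A root gives a pair $(\tau,\xi')$ with $\theta_{\tau,\xi'}(z_1)\equiv_{LP}t$. Let $\xi$ be given by the claim. The values of any element of $B$ at $\xi$ and $\xi'$ agree to valuation $c_1L^2P^2/q^r\geq P$. Consequently $f-\vartheta'(h)\in B_C$ has valuation at least $P$ at every root. Fix $l$ with $q^l\geq L+2$. Then $f^{q^l}-\vartheta'(h^{q^l})$ is divisible in $B_C$ by $z_1^{\lceil P/\kappa_0\rceil}$. Since $\cO_C$ is faithfully flat over $k[[z_1]]$, we conclude that
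\[
f^{q^l}\in\vartheta'(R)+z_1^{\lceil P/\kappa_0\rceil}B\subseteq\vartheta(R)+\{v\geq P\}.\qedhere
\]
\end{proof}

\section{The support of Iwasawa modules of dimension one}
Let $\cM(G)$ be the category of profinite $k$-representations $M$ of $G$ which are finitely generated over $\Lambda$ and satisfy $\dim_kM/\fm^iM=O(i)$. These are the duals of the admissible smooth representations of Gelfand--Kirillov dimension at most one. Let $\overline{\cM}(G)$ be the Serre quotient by the finite modules. Its objects have finite length, by additivity of Hilbert multiplicities. In this section we show that the equations of the moment map hold approximately on every $M$.

\subsection{Microlocalization}
Let $M\in\cM(G)$. A \emph{parameter} for $M$ is a homogeneous polynomial $y\in k[z_1,z_2,z_3]$ of degree $d>0$ such that $\gr M/y\gr M$ is finite. Taking a product of conjugates, we assume that $y$ is $G$-invariant as an element of $\gr\Lambda$. We also view $y$ as an element of $R$.

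The microlocalization $Q$ of $\Lambda$ at $y$ is a complete filtered ring, flat over $\Lambda$, with $\gr Q=(\gr\Lambda)[1/y]$. The module $V=Q\otimes_\Lambda M$ has a complete filtration $(V^i)_{i\in\mathbb Z}$ with $\gr V=(\gr M)[1/y]$ (cf.\ \cite{LvO}, Chapter IV, and \cite{AWZ}, Section 4). We write $v$ for the resulting valuation on $V$, which is $G$-invariant. Comparing graded pieces, we find $i_0\ge0$ such that $\fm^iM\to V^i$ is bijective for all $i\geq i_0$. So $M\to V$ has finite kernel and open image.

Comparison with a product of two parameters shows that the filtered space $V$ does not depend on $y$. The morphisms in $\overline{\cM}(G)$ are exactly the continuous $G$-equivariant linear maps between the spaces $V$, and these are $Q$-linear for a common parameter. If $q^n>d$, then $\sigma_n(y)$ has symbol $y^{q^n}$. It is therefore bijective on $V$ and raises valuations by exactly $dq^n$.

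\begin{lemma}\label{period}
Let $q^n>d$, $f\in R$ and $b\leq q^{2n}$. If $\sigma_n(f)M$ maps into $V^b$, then $w(\sigma_n(f))\geq b-dq^n-i_0$.
\end{lemma}
\begin{proof}
Every nonzero vector has the form $\sigma_n(y)^ju$ with $j\in\mathbb Z$ and $i_0\leq v(u)<i_0+dq^n$. By Lemma \ref{sigma}, conjugation by $\sigma_n(y)^j$ changes $\sigma_n(f)$ by an operator of valuation at least $q^{2n}-dq^n$. Since $u$ comes from $M$, the bound follows.
\end{proof}

\begin{lemma}\label{simple}
If $M$ is simple in $\overline{\cM}(G_0)$, there is an integer $c$ such that $\Lambda u\supseteq V^{v(u)+c}$ for all nonzero $u\in V$.
\end{lemma}
\begin{proof}
The $Q$-module $V$ is simple. Let $t\in\Lambda$ have symbol $y$, so that $V$ is finite dimensional over $k((t))$. Let $\alpha(\lambda)=t^{-1}\lambda t$ on $Q$. As $\gr Q$ is commutative, $\alpha^{p^j}-1=(\alpha-1)^{p^j}$ raises degrees by at least $p^j$. Thus $\alpha^a$ is defined for $a\in\Zp$ and depends continuously on $a$.

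Write $u=t^au'$ with $u'\in V^0\setminus V^d$. Then $\Lambda u=t^a\alpha^a(\Lambda)u'$. Now let $(a,u')$ be any pair in the compact set $\Zp\times(V^0\setminus V^d)$. The $k((t))$-span of $\alpha^a(\Lambda)$ is dense in $Q$. So finitely many vectors $\alpha^a(\lambda_i)u'$ span a $k[[t]]$-lattice in $V$, and they span the same lattice for all nearby pairs. Compactness gives the result.
\end{proof}

\subsection{Existence of characteristic points}
By Lemma \ref{sigma}, $\sigma_n$ makes $M_n=M/\fm^{q^{2n}}M$ an $R$-module. Its dimension over $k$ is $O(q^{2n})$.

\begin{definition}
A point $\theta$ is \emph{characteristic} for $M$, with constant $c>0$, if $\cO_C\otimes_{R,\theta}M_n$ surjects onto $\cO_C/\{v\geq cq^n\}$ for all large $n$.
\end{definition}

This property depends only on the valuation $v\circ\theta$ on $R$, and is preserved by $G_0$.

\begin{proposition}\label{exist}
Every infinite $M\in\cM(G_0)$ has a characteristic point.
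\end{proposition}
\begin{proof}
\emph{Construction of the point.} Put $w_n=w(\sigma_n(f))$. By Lemma \ref{sigma}, $w_{n+1}\geq\min(qw_n,q^{2n})$. Hence $\min(q^{-n}w_n,q^{n-1})$ is nondecreasing, and $\nu(f)=\lim q^{-n}w_n\in[0,\infty]$ exists. For an ideal $\fa\subseteq R$, write $f\prec\fa$ if $fM_n\subseteq\fa M_n$ for infinitely many $n$. The function $\mu=\nu$ satisfies
\begin{gather*}
\mu(f+g)\geq\min(\mu(f),\mu(g)),\quad\mu(fg)\geq\mu(f)+\mu(g),\quad\mu(f^q)=q\mu(f),\\
\mu(1)=0,\quad\mu(z_j)\geq1,\quad\mu(yf)=d+\mu(f),\quad\mu(f)\geq\mu(\fa)-d\ \text{ if }f\prec\fa.
\end{gather*}
Here $\mu(\fa)$ is the minimum over a finite set of generators, and the last inequality comes from Lemma \ref{period}.

By Zorn's lemma, there is a maximal function $\mu:R\to[0,\infty]$ with these properties. We apply the smoothing argument of \cite{Ber}, Theorem 1.2.1. If $\mu(h)<\infty$, the function $f\mapsto\lim_i(\mu(h^if)-i\mu(h))$ dominates $\mu$. It has all the listed properties, because $f\prec\fa$ implies $hf\prec h\fa$. So it equals $\mu$, and therefore $\mu(hf)=\mu(h)+\mu(f)$. It follows that $\mu=v\circ\theta$ for a point $\theta$. Put $\eta=\theta(y)\neq0$, and let $\cO$ be the valuation ring of the fraction field of $\theta(R)$.

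Suppose that $\theta$ is not characteristic. A finitely presented module over a valuation ring is a direct sum of cyclic modules. So for some arbitrarily large $n$, which we now fix, there is an integer $1\le e\leq q^n/(24qd)$ such that $\eta^{e-1}$ kills $\cO\otimes_RM_n$. Multiplying the finitely many relations which express this by $\eta$, we see that $\eta^e$ kills $B\otimes_RM_n$, for a subring $B\subseteq\cO$ generated over $\theta(R)$ by finitely many elements of positive valuation. In particular, $B/\{v\geq N\}$ is finite for every $N$.

\emph{Passage to higher levels.} Let $W_i=B\otimes_kM_{n+i}$. Let $I_i$ be the ideal generated by the three commuting operators $\theta(z_j)^{q^i}-b_j^{q^{n+i}}$ on $W_i$. Denote by $S(i,N,a)$ the assertion $\eta^aW_i\subseteq I_i^NW_i$. Then $S(0,1,e)$ holds, and $S(i,N,a)$ implies $S(i,jN,ja)$. We claim that $S(i,N,a)$ implies $S(i+l,N',a)$ provided that
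\begin{equation}\label{range}
N\geq q^l(N'+2),\qquad a+(N'+1)q^{i+l}\leq q^{n+2i}/(2d).
\end{equation}

Put $\overline W=W_{i+l}/I_{i+l}^{N'}W_{i+l}$. By the first inequality, a monomial of degree $N$ in three variables is divisible by a monomial of degree $N'$ in their $q^l$-th powers. So $\eta^a\overline W$ lies in the image of $B\otimes\fm^{q^{2(n+i)}}M$. By the second inequality, this image lies in $\sigma_{n+i+l}(y)^j\overline W$, where $j=\lfloor a/q^{i+l}\rfloor+N'+1$. Now $\sigma_{n+i+l}(y)\equiv\eta^{q^{i+l}}$ modulo $I_{i+l}$. Hence $\eta$ is nilpotent on $\overline W$ and
\[
\eta^a\overline W\subseteq\eta^{q^{i+l}(j-N')}\overline W\subseteq\eta^{a+1}\overline W.
\]
This gives $\eta^a\overline W=0$, as claimed.

Put $N_i=2^i+2$ and $a_i=3e(2q)^i$. We have $2qN_i=q(N_{i+1}+2)$. So multiplication by $2q$, followed by the claim with $l=1$, proves $S(i,N_i,a_i)$ by induction. Apply the claim once more, with $N'=1$ and $l$ maximal such that $3q^l\leq N_i$. In each of these applications, the second inequality of (\ref{range}) follows from the bound on $e$. As $a_i\leq9qe\,q^{i+l}$, we obtain
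\begin{equation}\label{infinite}
\eta^{9qe\,q^i}W_i\subseteq I_iW_i\qquad\text{for infinitely many }i.
\end{equation}

\emph{The contradiction.} We use a standard device from the theory of Frobenius splittings. The domain $B$ is finite over $B^q$. So there is an additive map $\phi_0:B\to B$ with $\phi_0(f^qg)=f\phi_0(g)$ and $\beta:=\phi_0(1)\neq0$. The map $\phi(g)=\phi_0(\beta^{q-2}g)$ has the same linearity and fixes $\beta^2$. Apply $\phi^i\otimes1$ to (\ref{infinite}), evaluated on the elements $\beta^2\otimes u$. We find that $b=\beta^2\eta^{9qe}\neq0$ kills $B\otimes_RM_{n+i}$ for infinitely many $i$.

Choose $N>v(b)+d$. Since $B/\{v\geq N\}$ is finite, we can clear denominators and find $g\in R$ with $\mu(g)<\infty$ and
\[
\theta(g)B\subseteq\theta(R)+\{v\geq N+\mu(g)\}.
\]
Let $\fa=\{f\in R:\mu(f)\geq N+\mu(g)\}$. Multiplication by $\theta(g)$ defines an $R$-linear map $B\to R/\fa$. It sends $b$ to the class of some $f$ with $\mu(f)=v(b)+\mu(g)$. Tensoring with $M_{n+i}$ shows that $f\prec\fa$. Hence $v(b)\geq N-d$, a contradiction.
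\end{proof}

\subsection{Nilpotence of characteristic points}
We first bound the number of characteristic points which can be separated by functions.

\begin{lemma}\label{count}
Fix $X\in\fl$. Let $\theta_1,\dots,\theta_r$ be points with a common value $\theta_j(X)=1+t\neq1$, such that each $\cO_C\otimes_{R,\theta_j}M_n$ surjects onto $\cO_C/\{v\geq P\}$. Suppose that there are $h_j\in\cO_C\otimes R$ with $v(h_j(\theta_j))\leq P/2$ and $v(h_j(\theta_i))\geq P$ for $i\neq j$. Then $rP\leq2v(t)\dim_kM_n$.
\end{lemma}
\begin{proof}
Put $z=[X]-1$. The surjections give a map $\cO_C\otimes_{k[[z]]}M_n\to(\cO_C/\{v\geq P\})^r$. Using the $h_j$, we see that its image contains all vectors of valuation at least $P/2$. Compare lengths, normalized so that $\cO_C/(a)$ has length $v(a)$.
\end{proof}

\begin{proposition}\label{nilp}
Every characteristic point of a module $M\in\cM(G_0)$ is nilpotent.
\end{proposition}
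\begin{proof}
Let $\theta$ be characteristic with constant $c$. We use Lemma \ref{count} with $P=cq^n$, where it gives $r=O(q^n)$.

Suppose first that the kernel of $\theta$ on $\fl$ has rank two. Then $\theta(Y)=u^{\lambda(Y)}$ for a surjective linear form $\lambda:\fl\to\Zp$. Replacing $\lambda$ by a unit multiple does not change $v\circ\theta$. Since $\mathfrak g$ is anisotropic, $\Zp^\times G_0\lambda$ is a neighbourhood of $\lambda$. So in a suitable basis, and for some $j$, all the points $(u,u^{p^ja},u^{p^jb})$ are characteristic, uniformly in $a,b\in\Zp$. Take $0\leq a,b<p^J$. Products of linear factors in the last two coordinates vanish at all of these points but one, and have valuation $O(Jp^J)$ at that one. For $p^J$ of size $q^{2n/3}$, the lemma gives $p^{2J}=O(q^n)$, which is false.

Thus the kernel has rank at most one. We can therefore choose $X\in\fl$ with $\theta(X)\neq1$ such that $\theta$ is injective on $\fl\cap X^\perp\supseteq[X,\fl]$. Put $t_\gamma=(\gamma\theta)(X)-1$, and rescale $v$ so that $v(t_1)=1$. Choose an open subgroup $G'\subseteq G_0$ so small that, for $\gamma\in G'$, the points $\gamma\theta$ have a common type and $v(t_\gamma)=1$.

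\emph{A capacity bound.} The conjugacy class of $X$ is a surface with tangent plane $X^\perp$. Shrink $G'$ so that all secants of the $G'$-orbit of $X$ have directions close to this plane. Then $t_\gamma\equiv_Nt_{\gamma'}$ forces $\gamma^{-1}X\gamma$ and $\gamma'^{-1}X\gamma'$ to be at $p$-adic distance $O(1/N)$. So $\{\gamma\in G':t_\gamma\equiv_Ns\}$ has Haar measure $O(N^{-2})$, uniformly in $s\in C$. It follows that the average of $v(1-t_\gamma/s)$ over $G'$ is at most a constant $c_3$, whenever $v(s)=1$.

A polynomial $\Phi\in\cO_C[t]$ with $\Phi(0)\neq0$ has at most $v(\Phi(0))$ roots of valuation one. The other roots $s$ satisfy $v(1-t_\gamma/s)\leq0$. Factoring $\Phi$ and averaging, we obtain
\begin{equation}\label{capacity}
\inf_{\gamma\in G'}v(\Phi(t_\gamma))\leq(1+c_3)\,v(\Phi(0)).
\end{equation}
By truncating and taking Frobenius powers, this extends to $\Phi\in\cO_C\otimes_kk[[t^{1/p^\infty}]]$.

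\emph{Finitely many conjugates.} Let $K$ be the completed perfection of $k((t))$, with $v(t)=1$. For a complete algebraically closed extension $C'$ of $K$, consider all points $\iota\circ\gamma\theta$, where $\gamma\in G'$ and $\iota:C\to C'$ is an isometric $k$-embedding with $\iota(t_\gamma)=t$. They have the same type, the same constant $c$ and the same value at $X$. Suppose that they meet $r$ orbits of $T=\exp(\Zp X)$. Proposition \ref{interp}, with $\varepsilon=1/2$, separates $rp^J$ points of these orbits, where $p^J>\delta cq^n/p$. By Lemma \ref{count}, $r$ is bounded independently of $C'$. Choose $C'$ so that the number of orbits is maximal. Then no new orbit appears over any extension of $C'$.

Assume now that $\det\theta=\ell(u)\ell(u')\neq0$. Then $\iota(\det\theta)$ takes only finitely many values. By uniqueness of factorization, and since $\iota$ is isometric, there are $u_1,\dots,u_s\in1+\fm_{C'}$ such that $\iota(u)\in\bigcup_iu_i^{\Zp}$ for all pairs $(\gamma,\iota)$ over all extensions of $C'$. Put $\epsilon=\min_iv(u_i-1)$ and
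\[
\Omega(S)=\prod_{i=1}^s\ \prod_{0\leq a<p^l}(S+1-u_i^a).
\]
This is a monic polynomial whose other coefficients have valuation at least $\epsilon$. For every pair $(\gamma,\iota)$, we have $v(\Omega(\iota(u)-1))\geq\epsilon lp^l/2$.

Fix $\gamma$, and make $C$ a $K$-algebra by $t\mapsto t_\gamma$. All three fields being perfect, the tensor norm on $C\otimes_KC'$ is power-multiplicative. So it is the maximum of the bounded multiplicative seminorms (cf.\ \cite{Ber}, Theorem 1.3.1). Each of these gives an embedding $\iota$ as above. Thus $\Omega(u-1)$ has valuation at least $\epsilon lp^l/2$ in $C\otimes_KC'$.

On the finite dimensional $K$-span of the coefficients of $\Omega$, choose a $K$-linear form $\lambda$ with $\lambda(1)=1$ which lowers valuations by at most $\epsilon/2$. This choice does not involve $\gamma$. The polynomial $\lambda(\Omega)\in K[S]$ is monic, and its other coefficients lie in $\fm_K$. So $\Phi=\lambda(\Omega)(u-1)\in\cO_C\otimes_kk[[t^{1/p^\infty}]]$ satisfies
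\[
\Phi(0)=(u-1)^{sp^l},\qquad v(\Phi(t_\gamma))\geq\epsilon(lp^l-1)/2\quad(\gamma\in G').
\]
For large $l$, this contradicts (\ref{capacity}). Hence $\det\theta=0$, and Lemma \ref{curve} applies.
\end{proof}

\begin{theorem}\label{support}
For $M\in\cM(G_0)$ there is $\kappa>0$ such that, for all large $n$ and all $f\in R$,
\[
v(\vartheta_n(f))\geq q^{2n}\quad\Longrightarrow\quad w(\sigma_n(f))\geq\kappa q^{2n}.
\]
\end{theorem}
\begin{proof}
The hypothesis says that $f$ lies in the $G_0$-stable ideal $\fa_n=\{f:v(\vartheta(f))\geq q^n\}$. By Lemma \ref{period}, it suffices to prove that $\sigma_n(\fa_n)M\subseteq\fm^{\lceil\kappa q^{2n}\rceil}M$ for some $0<\kappa\leq1$ and all large $n$.

This property holds for finite modules. It is also stable under extensions. Indeed, if it holds for a submodule and the quotient, then $\sigma_n(f)^2M\subseteq\fm^{\lceil\kappa q^{2n}\rceil}M$ for $f\in\fa_n$. Since $\fa_{n+1}\subseteq\fa_n$ and $\sigma_{n+1}(f)\equiv\sigma_n(f)^q$ modulo $\fm^{q^{2n}}$, it holds for $M$ with constant $\kappa/q^2$.

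We may therefore assume that $M\subset V$ is simple in $\overline{\cM}(G_0)$. The preimage of $\fa_nM_n$ in $M$ is a $\Lambda$-submodule. Suppose that it contains a vector of valuation $a$. By Lemma \ref{simple} it contains $V^{a+c}$, so that $z_1^jM_n\subseteq\fa_nM_n$ for $j=\lceil(a+c)/q^n\rceil$. By Propositions \ref{exist} and \ref{nilp}, $M$ has a characteristic point $\theta=\theta_{\tau,\xi}$. Rescale $v$ so that $v(\xi)=1$, and let $c'$ be its constant. Then $v(\theta(\fa_n))\geq q^n$ and $v(\theta(z_1))=\kappa_0$. Hence $j\kappa_0\geq\min(1,c')q^n$. This bounds $a$ from below by a positive multiple of $q^{2n}$.
\end{proof}

\section{Iwasawa modules as sections of equivariant vector bundles}
We now combine Theorems \ref{image} and \ref{support} to construct the equivalence, and then derive its consequences.

\subsection{Weil modules}
Let $F_m$ be the total ring of fractions of $A_m$, a product of four copies of $k((x^{2q^m}))$. On a finitely generated $F_m$-module, we use the valuation defined by any $A_m$-lattice.

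\begin{definition}\label{weil}
A \emph{Weil module} for $G$, of depth $m\geq0$, is a finitely generated $F_m$-module $V$ with a continuous semilinear $G$-action satisfying the following condition. There is $\kappa>0$ such that, for all large $n$, all $g\in R$ and all $f\in A_m$,
\[
f\equiv_{q^{2n-m}}\vartheta_n(g)\quad\Longrightarrow\quad w(\sigma_n(g)-f)\geq\kappa q^{2n}.
\]
A morphism of Weil modules is a $G$-equivariant map which is $F_{m'}$-linear for some $m'$.
\end{definition}

By (\ref{level}), such an $f$ exists for each $g$. By linearity and continuity, it suffices to check the condition for $g=[Y]$, uniformly in $Y$. Restriction of scalars turns a Weil module of depth $m$ into one of any greater depth. For $G=D^\times$, a Weil module is induced from its component at $\tau=1$. This component is a Weil module in the sense of the introduction, and we obtain the category described there.

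\begin{remark}\label{example}
The basic example is the restriction to the diagonal of the Poincar\'e biextension of $H\times H$ (cf.\ \cite{Mum}). Explicitly, a point $a$ of $H$ lifts, locally in the flat topology, to a point $\tilde a$ of $\varprojlim_pH$. Define a line bundle $\mathcal L$ by local generators $[\tilde a]$ and the relations $[\tilde a+t]=e(t,a)[\tilde a]$ for $t\in T_pH$, where $e$ is the Weil pairing. The group $D^1$ acts by $[\tilde a]\mapsto[\gamma\tilde a]$. Over $H[q^n]$, the element $\exp(q^nY)$ fixes $a$ and acts by $e_{q^n}(Ya,a)$. So the two eigenspaces $\omega^\pm$ of $-1$ on $H^0(H,\mathcal L)[1/x]$ are Weil modules for $D^1$, of dimension one over $k((x^2))$.

The Weil modules of depth zero supported at $\tau=1$ are therefore the modules $\omega^+\otimes N$, where $N$ is a semilinear representation over $k((x^2))$ on which $G_n$ acts as $1+O(x^{\kappa q^{2n}})$. This is a super-H\"older condition, the analogue of local analyticity in characteristic $p$ (cf.\ \cite{BR}). A Weil module $V$ of any depth $m$ embeds in the Weil module $F_0\otimes_{F_m}V$ of depth zero.
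\end{remark}

\subsection{The equivalence of categories}
\begin{proposition}\label{calculus}
For $M\in\cM(G)$, the microlocalization $V$ is a Weil module of some depth $m$. This structure is canonical and functorial, up to increasing $m$.
\end{proposition}
\begin{proof}
Take $\kappa\leq1$ as in Theorem \ref{support}, and let $n$ be large. An \emph{$n$-fraction} for $f\in\widetilde A$ is a pair $(g,h)\in R^2$ such that $\sigma_n(h)$ is invertible on $V$ and
\[
\vartheta_n(g)\equiv_{q^{2n}}\vartheta_n(h)f,\qquad w(\sigma_n(h)^{-1})\geq-\kappa q^{2n}/6.
\]
Its \emph{value} is the operator $\sigma_n(h)^{-1}\sigma_n(g)$.

Let $(g,h)$ and $(g',h')$ be $n$-fractions for the same $f$. Denote their images under $\sigma_n$ by $\mathsf g,\mathsf h,\mathsf g',\mathsf h'$. Then
\[
\mathsf h'\mathsf h(\mathsf h^{-1}\mathsf g-\mathsf h'^{-1}\mathsf g')=(\mathsf h'\mathsf g-\mathsf h\mathsf g')-[\mathsf h',\mathsf h]\,\mathsf h'^{-1}\mathsf g'.
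\]
Theorem \ref{support} applies to $h'g-hg'$, and $w([\mathsf h',\mathsf h])\geq q^{2n}$. Hence the two values agree to valuation $\kappa q^{2n}/2$.

Choose $l$ with $dq^{2-l}\leq\kappa/6$, and put $h_n=y^{q^{n-l}}$. Then $\sigma_n(h_n)=\sigma_{2n-l}(y)$ has an inverse of valuation $-dq^{2n-l}$. Also, $v(\vartheta_n(h_n))\geq\varepsilon q^{2n}$ for a fixed $0<\varepsilon\le1$. Take $m$ from Theorem \ref{image}. By (\ref{level}), $\vartheta_n(h_n)\in A_m+\{v\geq q^{2n}\}$ for large $n$. So every $f\in A_m$ has an $n$-fraction $(g_n,h_n)$, for all $n$ beyond a bound independent of $f$.

The pair $(g_{n+1}^q,h_{n+1}^q)$ is again an $n$-fraction, and it has the same value as the $(n+1)$-fraction $(g_{n+1},h_{n+1})$. Therefore the limit
\[
\Psi(f)=\lim_{n\to\infty}\sigma_n(h_n)^{-1}\sigma_n(g_n)
\]
exists for the valuation $w$. It agrees to valuation $\kappa q^{2n}/2$ with the value of any $n$-fraction for $f$.

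The pairs $(1,1)$, $(g_n+g_n',h_n)$ and $(g_ng_n',h_n^2)$ are $n$-fractions for $1$, $f+f'$ and $ff'$. By Lemma \ref{sigma}, the value of the last pair agrees with the product of the two values to valuation $q^{2n}/3$. So $\Psi$ is a homomorphism of $k$-algebras. Conjugating fractions gives $\gamma\Psi(f)\gamma^{-1}=\Psi(\gamma f)$ for $\gamma\in G$. If $v(f)\geq q^{2n}$, then $(0,1)$ is an $n$-fraction for $f$. So $\Psi$ is continuous.

If $f\equiv_{q^{2n-m}}\vartheta_n(g)$, then $(g^{q^m},1)$ is an $(n-m)$-fraction for $f$. Hence
\[
w(\sigma_n(g)-\Psi(f))\geq\kappa q^{2n-2m}/2.
\]
For $g=y$ and large $n$, this gives an element $f\in A_m$ with $v(f)>0$ which acts bijectively and raises valuations by exactly $dq^n$. So $V$ is finite dimensional over $k((f))$, and $\Psi$ makes it a finitely generated $F_m$-module. On each of the four components, the given valuation is proportional to a lattice valuation, up to a bounded error. The last display is thus the condition of Definition \ref{weil}.

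The characterization by fractions shows that $\Psi$ is independent of the choices. For two modules we can use the same $y,\kappa,l,m$ and $g_n$. A $Q$-linear map then commutes with $\Psi$.
\end{proof}

In any Weil module and for large $n$, the operator $b_1^{q^n}$ agrees to leading order with a scalar of order $\kappa_0q^n$ on each component. So we may also use $z_1^{q^{n-l}}$ as a denominator. More precisely, for every large $l$ there is $m$ such that, for $f\in A_m$,
\begin{equation}\label{formula}
\Psi(f)=\lim_{n\to\infty}b_1^{-q^{2n-l}}\sigma_n(g_n),\qquad\text{where }\ \vartheta_n(g_n)\equiv_{q^{2n}}\vartheta_n(z_1^{q^{n-l}})f.
\end{equation}

\begin{theorem}\label{main}
Let $G$ be an open subgroup of $D^1$, or the group $D^\times$ with a fixed central character. Microlocalization is an exact equivalence from $\overline{\cM}(G)$ to the category of Weil modules for $G$. A quasi-inverse sends a Weil module of depth $m$ to any $G$-stable $A_m$-lattice in it.
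\end{theorem}
\begin{proof}
Proposition \ref{calculus} defines the functor, which is exact and faithful. A morphism of Weil modules is continuous and $G$-equivariant, so the functor is full.

Let $V'$ be a Weil module of depth $m'$. As $G$ is compact modulo its centre, there is a $G$-stable $A_{m'}$-lattice $M\subset V'$. By the observation preceding (\ref{formula}), $M$ is finite free over $k[[b_1]]$. Thus $M\in\cM(G)$, and $M$ is an open subspace of its microlocalization $V$.

Let $f\in A_m$ and $g_n$ be as in (\ref{formula}), with $m\geq m'$. Definition \ref{weil}, applied to $V'$, gives
\[
\sigma_n(g_n)u-b_1^{q^{2n-l}}fu\in b_1^{\lfloor\kappa'q^{2n}\rfloor}M\qquad(u\in M),
\]
where $\kappa'>0$ depends only on $V'$. We choose $l$ so that $q^{-l}<\kappa'$. Dividing by $b_1^{q^{2n-l}}$ in $V$ and passing to the limit, we get $\Psi(f)u=fu$. So $M$ is an $A_m$-lattice in both $V$ and $V'$, with the same actions of $A_m$ and $G$. Hence $V\cong F_m\otimes_{A_m}M\cong V'$.
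\end{proof}

\begin{remark}
Multiplication by a power of $p$ on $H$ identifies $A$ equivariantly with $A_m$. A stable lattice in a Weil module is therefore the space of sections of an equivariant vector bundle on $\operatorname{Spf}A$, which consists of four copies of $H/\pm1$.
\end{remark}

\subsection{Restriction to subgroups and multiplicities}
\begin{corollary}\label{uniform}
Let $\pi$ be an admissible smooth $k$-representation of $G$ of Gelfand--Kirillov dimension at most one.
\begin{enumerate}[leftmargin=*]
\item[1.] There is an integer $r$ such that, for every open subgroup $G'\subseteq G_0$, every chain of $G'$-subrepresentations of $\pi$ has at most $r$ infinite dimensional successive quotients.
\item[2.] For every $\gamma\in G\cap D^1$ of infinite order, $\pi^\gamma$ is finite dimensional.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $M$ be the image of $\pi^\vee$ in $V$, and fix $m$ as in (\ref{formula}). Let $M'\subseteq M$ be a closed subspace stable under some $G_j$. It is open in the closed subspace $V'=k((b_1^{q^j}))M'$ of $V$. Formula (\ref{formula}) involves only the groups $G_n$ with $n$ large, so $A_mM'\subseteq V'$. As $A_mM'$ is compact, it contains $M'$ with finite index. Thus $M'$ is open in $F_mM'$. Part 1 follows, with $r$ the length of $V$ over $F_m$.

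In part 2, a power of $\gamma$ equals $\exp Y$ with $0\neq Y\in\fl$. By Lemma \ref{curve}, every component of $\vartheta([Y])-1$ is nonzero. So $\exp(q^nY)-1$ is bijective on $V$ for large $n$, and it has finite cokernel on $\pi^\vee$.
\end{proof}

Reducing a stable lattice modulo a uniformizer, we see that part 1 also holds for chains of closed subspaces in an admissible Banach representation of $G_0$ of dimension at most one.

Finally, assume that $p\geq5$. Let $\mathfrak n$ be the maximal ideal of $k[[D^1\cap(1+\Pi\cO_D)]]$. The \emph{multiplicity} of $M\in\cM(D^\times)$ is $\mu(M)=\lim_i(\dim_kM/\mathfrak n^iM)/i$. For the modules considered in \cite{HW2}, this is the multiplicity of the associated graded module.

\begin{corollary}\label{four}
Let $M\in\cM(D^\times)$, and let $V_1$ be the component at $\tau=1$ of its Weil module, of depth $m$. Then
\[
\mu(M)=4q^{-m}\dim_{k((x^{2q^m}))}V_1,
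\]
and this number is an integer divisible by four. It equals four for a stable lattice in the module induced from $\omega^\pm$.
\end{corollary}
\begin{proof}
The pairing $e_p$ is trivial on $\alpha_p\times\alpha_p$ and induces a perfect pairing of $\alpha_p$ with $H[p]/\alpha_p$. So $e_p(Yx,x)-1$ has order at least $p+1$ for $Y\in\cO_D$, and exactly $2p$ if $Y$ is a uniformizer. Let $Y_1,Y_2,Y_3$ be $\Pi,\mathbf i\Pi,p\mathbf i$. By (\ref{pairing}), the series $\langle Y_jx,x\rangle-1$ have orders $2$, $2$ and at least $4$. The same holds for the conjugates of the $Y_j$.

Put $c_j=\exp(Y_j)-1$. The ideal $\mathfrak n^i$ is topologically spanned by the monomials $c_1^{a_1}c_2^{a_2}c_3^{a_3}$ with $a_1+a_2+2a_3\geq i$ (cf.\ \cite{HW1}, Section 2.2). We may assume that $M\subset V$. Give $V$ the $x$-adic lattice valuation. Definition \ref{weil} then yields a constant $c$ with
\[
\{u\in V:v(u)\geq2i+c\}\subseteq c_1^iM\subseteq\mathfrak n^iM\subseteq\{u\in V:v(u)\geq2i-c\}
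\]
for all $i$. The four components of $V$ have the same dimension, which gives the formula. The inclusions also show that $\mu(M)$ is the rank of $M$ over $k[[c_1]]$, and hence an integer. Since $q$ is odd, it is divisible by four.
\end{proof}

\begin{remark}
Under the genericity hypotheses of \cite{HW2}, the dual of $\mathrm{JL}(\bar\rho)$ has multiplicity four (see also the introduction of \cite{Xia}). Its Weil module therefore has the same size as that of the line bundle of Remark \ref{example}, which is the smallest possible.
\end{remark}

\end{document}
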